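\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Computing homogenized coefficients from samples of logarithmic size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately the homogenized coefficient of a random medium can be recovered from $M$ independent samples of side $L$. The law of the medium is unknown, stationary, uniformly elliptic and of finite range of dependence. We prove that the best possible error is of order $(ML^d)^{-1/2}+e^{-\Theta(L)}$. The upper bound comes from an explicit method, which cuts the samples, reassembles the pieces and extrapolates in the number of cuts. Its bias is exponentially small, whereas existing methods stop at the order $L^{-d}$. In dimension $d\geq3$, the smallest sample side that permits a small error $\delta$ at contrast $\Lambda$ is shown to be of order $\sqrt\Lambda\,\log(1/\delta)$.
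\end{abstract}

\section{Introduction}

In~\cite{GLL}, Gorynina, Le Bris and Legoll justify, for periodic media, a coupling method of Cottereau~\cite{cottereau} that evaluates a homogenized coefficient from a bounded sample of the fine-scale structure. That method was designed for random materials, with the aim of removing the \emph{bias} due to the finite size of the sample. Unlike the statistical error, the bias survives averaging over many samples. It therefore sets the size of a representative volume element, a question that goes back to Hill~\cite{hill} (see also~\cite{DW,kanit}). We ask here how small the bias can be made, by any method whatsoever.

\medskip

The answer is that it can be made exponentially small in the side of the sample, with no loss in the order of the statistical error, and that it cannot be made smaller.

\medskip

We consider the equation
\begin{equation}\label{eq:diffusion}
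-{\rm div}\big(k(x/\varepsilon)\nabla u_\varepsilon\big)=f
\end{equation}
in dimension $d\geq2$. The coefficient $k$ is a stationary random field of symmetric matrices, with $I\leq k\leq\Lambda I$ and a finite range of dependence, which we take as unit of length. No regularity is assumed, and the law of $k$ is unknown. The data are $M$ independent samples of $k$ on a cube of side $L$, so that $L$ plays the role of $1/\varepsilon$ in~\cite{GLL}. Their total volume is $N=ML^d$. We denote by $\cR(L,M)$ the smallest root mean square error on the homogenized coefficient $k^\star$ that a method can guarantee from these data.

The known bounds on the bias are algebraic. Imposing boundary conditions on the sample is expected to produce a bias of order $L^{-1}$~\cite{CJOX}. Oversampling yields a total error close to $L^{-d/2}$ for $d=3,4$~\cite{BFJR}. A zero-order term combined with Richardson extrapolation brings the bias down to $L^{-d}$, up to logarithms~\cite{GNO,GO}. The same order is obtained by periodizing the law when this law is known, and the leading term is identified for Gaussian ensembles in~\cite{CJOX}. The multiscale algorithms of~\cite{mourrat,HMS} reach an accuracy $\delta$ from a volume of order $\delta^{-2}$, which is optimal, but they need connected samples whose side is a power of $1/\delta$. The exponentially small resonance errors of~\cite{AAP} concern periodic media.

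\medskip

We establish the following three facts.
\begin{description}
\item[(i)] The matrix $k^\star$ is the sum of a geometrically convergent series of expectations of bounded local functions of the medium, and these functions do not depend on the law (Theorem~\ref{th:representation}). This gives an exactly unbiased estimator that uses samples of random size.
\item[(ii)] For every $\Lambda>1$ and all $L,M\geq1$ (Theorems~\ref{th:error} and~\ref{th:optimal}),
\[
c_\Lambda\big(N^{-1/2}+e^{-C_\Lambda L}\big)\leq\cR(L,M)\leq C_\Lambda\big(N^{-1/2}+e^{-c_\Lambda L}\big).
\]
Samples of side $O(\log(1/\delta))$ and of total volume $O(\delta^{-2})$ are thus necessary and sufficient for an accuracy $\delta$. The constants in the upper bound are explicit powers of $\Lambda$. Even for $M=1$, the bias decays faster than any power of $L$.
\item[(iii)] For $d\geq3$ and $\Lambda\geq2$, with constants that depend only on $d$ (Theorem~\ref{th:optimal}),
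\[
c\,\Lambda^{-C}e^{-CL/\sqrt\Lambda}\leq\inf_{M}\cR(L,M)\leq C\Lambda^2e^{-cL/\sqrt\Lambda}.
\]
\end{description}
In particular, no method that reads the coefficient in a fixed cube, the coupling method included, is unbiased for all such media. The length in (iii) measures the information contained in a sample. It differs from the homogenization length of~\eqref{eq:diffusion}, which is bounded by a power of $\Lambda$ in~\cite{AKL}.

\medskip

Our starting point is the classical expansion of $k^\star$ in terms of correlation functions~\cite{GP,milton}. The term of order $m$ involves $m$ points at arbitrary distances. These points, however, split into independent clusters, each of which fits in a cube of side $m$. The difficulty is to recombine the clusters without losing the cancellations that keep each term bounded. We do so by assembling genuine media from pieces of the samples, and by extrapolating in two parameters of the assembly.

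Several tools are borrowed. Expansions in the law have been used to prove analyticity of $k^\star$ in a volume fraction, for instance in~\cite{BG}. Large media are built from small tiles in computational micromechanics~\cite{tiles}. Extrapolating a bounded polynomial in a combinatorial parameter is an idea from query complexity~\cite{BCWZ,AS}. The laws used for the lower bounds adapt a construction of Shearer~\cite{shearer}. No result from quantitative homogenization enters the proofs of (i)--(iii).

\medskip

Section~\ref{sec:approach} describes the method and Section~\ref{sec:analysis} contains the upper bounds. Section~\ref{sec:optimal} is devoted to the lower bounds, the high-contrast case being treated in Appendix~\ref{sec:contrast}.

\medskip

Some questions remain open. We reach the rate $N^{-1/2}$ with samples of side $\Lambda\log(1/\delta)$ rather than $\sqrt\Lambda\log(1/\delta)$. We do not claim that our bias bound is optimal when $M\ll L^2$, and the lower bound in (iii) is not proved for $d=2$. Finally, (i)--(iii) count data and not operations. The computational cost is addressed, up to logarithms, in Remark~\ref{rem:cost}, and we report no numerical tests.

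\section{Presentation of the computational approach}\label{sec:approach}

\subsection{Mathematical setting}

For an integer $L\geq1$, let $Q_L=[0,L)^d$. The points $z\in\ZZ^d$ are called \emph{sites} and the sets $z+Q_1$ \emph{cells}. Two sites, or their cells, are \emph{adjacent} if $|z-z'|_\infty\leq1$. Matrices are measured in the operator norm. The positive constants $c,C$ depend only on $d$, and $c_\Lambda,C_\Lambda$ also depend on $\Lambda$.

For $\Lambda>1$, let $\cP_\Lambda$ be the set of laws of measurable fields $k$ of symmetric matrices such that
\begin{itemize}
\item $I\leq k\leq\Lambda I$, and the law is invariant under translations by $\ZZ^d$;
\item the restrictions of $k$ to two unions of cells are independent whenever no cell of the first is adjacent to a cell of the second.
\end{itemize}
Every uniformly elliptic, stationary, symmetric field of finite range takes this form after rescaling.

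We also need auxiliary fields that are only $\ell\ZZ^d$-stationary, for some integer $\ell$, and possibly not ergodic. On stationary vector fields we use the scalar product $\langle F,G\rangle=\EE\fint_{Q_\ell}F\cdot G$. Let $\cV$ be the closure of the set of gradients of stationary $H^1_{\rm loc}$ functions of finite mean square $H^1$ norm, and let $\Pi$ be the orthogonal projection onto $\cV$. We set
\begin{equation}\label{eq:kstar}
\xi\cdot k^\star\xi=\min_{G\in\cV}\ \langle\xi+G,k(\xi+G)\rangle.
\end{equation}
For ergodic fields, this is the homogenized coefficient~\cite[Chapter~7]{JKO}. It is convenient to write
\[
k=k_0(I-\kappa b),\qquad k_0=\frac{\Lambda+1}2,\qquad\kappa=\frac{\Lambda-1}{\Lambda+1},\qquad|b|\leq1.
\]
A \emph{window of side $l$} is a random field on $Q_l$ with the same law as $b|_{Q_l}$.

An \emph{estimator} $\widehat k$ is a measurable, possibly randomized, function of $M$ independent copies of $k|_{Q_L}$. We define
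\[
\cR(L,M)=\inf_{\widehat k}\ \sup_{\cP_\Lambda}\ \EE\big[|\widehat k-k^\star|^2\big]^{1/2},\qquad N=ML^d.
\]

\subsection{Patchwork media}\label{sec:patchwork}

Fix integers $1\leq t\leq\ell$ and set $\nu=d\,3^{d-1}$. We split $\ZZ^d$ into the blocks $B_y=\ell y+\{0,\dots,\ell-1\}^d$, $y\in\ZZ^d$.

\paragraph{Cuts.}
For each $y\in\ZZ^d$ and $1\leq i\leq d$, draw independently a uniform subset $\Theta_{y,i}$ of cardinality $t$ of $\ell y_i+\{0,\dots,\ell-1\}$. A site $z\in B_{y'}$ is \emph{tested} by the $\nu$ pairs $(y,i)$ such that $y_i=y_i'$ and $|y-y'|_\infty\leq1$. It is \emph{erased} if $z_i\in\Theta_{y,i}$ for one of these pairs. Each block thus carries $t$ plates in each direction, which extend sideways over the neighbouring blocks.

\paragraph{Pieces.}
The connected components, for adjacency, of the set of non-erased sites are the \emph{pieces}. A piece that meets $B_y$ is contained in the union of the $3^d$ blocks around $B_y$. Indeed, pick $a_i^\pm\in\Theta_{y\pm e_i,i}$. The box $\prod_i[a_i^-,a_i^+]$ lies in this union and contains $B_y$ in its interior, and all its boundary sites are erased.

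For a piece $P$, let $o(P)$ be the coordinatewise minimum of its sites, and let $z(P)$ be its first site in lexicographic order. The cells of $P-o(P)$ lie in $Q_{3\ell}$.

\paragraph{Filling.}
Let $(W_z)_{z\in\ZZ^d}$ be independent windows of side $3\ell$, independent of the cuts. The \emph{patchwork} is
\begin{equation}\label{eq:patchwork}
b_t(x)=\begin{cases}W_{z(P)}\big(x-o(P)\big)&\text{on the cells of the piece $P$,}\\0&\text{on erased cells,}\end{cases}
\end{equation}
and we set $k_t=k_0(I-\kappa b_t)$. This field is $\ell\ZZ^d$-stationary. Its restriction to the cells of $B_y$ involves only cuts and windows attached to blocks $B_{y'}$ with $|y'-y|_\infty\leq2$. Hence the law of $k_t(5\ell\,\cdot)$ belongs to $\cP_\Lambda$.

\paragraph{Extrapolation.}
The original medium formally corresponds to $t=0$, a value that cannot be realized with windows of bounded side. Let $\phi_0,\phi_1,\dots$ be the orthonormal polynomials of the uniform probability on $\{1,\dots,\ell\}$. For an integer $1\leq D\leq\ell/2$, the \emph{weights of degree $D$} are
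\begin{equation}\label{eq:weights}
w_t=\frac1\ell\sum_{n=0}^D\phi_n(0)\,\phi_n(t),\qquad1\leq t\leq\ell.
\end{equation}
In its simplest form, the method approximates $k^\star$ by $\sum_tw_t\,k_t^\star$.

\section{Error analysis}\label{sec:analysis}

After two preliminary lemmas (Section~\ref{sec:tech}), we estimate the error of this simplest form (Section~\ref{sec:extrap}). We then apply the extrapolation separately to each term of an expansion of $k^\star$. This gives an exact local representation (Section~\ref{sec:rep}), from which the optimal error bound follows (Section~\ref{sec:error}).

\subsection{Two preliminary lemmas}\label{sec:tech}

The correlation functions of a field $b$ are $\cK_p[b](x_1,\dots,x_p)=\EE[b(x_1)\otimes\dots\otimes b(x_p)]$. They are defined almost everywhere.

\begin{lemma}\label{lem:expansion}
There are numbers $c_m$, depending only on $\Lambda$, and, for each stationary symmetric field $b$ with $|b|\leq1$, symmetric matrices $\mu_m(b)$ with $|\mu_m(b)|\leq1$, such that
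\begin{gather}
k^\star=k_0I+\sum_{m\geq1}c_m\,\mu_m(b),\label{eq:expansion}\\
|c_m|\leq8\Lambda^{3/2}e^{-2m/\sqrt\Lambda},\qquad\sum_{m>J}|c_m|\leq4\Lambda^2e^{-2J/\sqrt\Lambda}\quad(J\geq0).\label{eq:tail}
\end{gather}
In addition, the following holds.
\begin{description}
\item[(a)] Let $b$ and finitely many fields $b_i$ be $\ell\ZZ^d$-stationary. If $\cK_p[b]=\sum_i\alpha_i\,\cK_p[b_i]$ for all $p\leq m$, with real $\alpha_i$, then $\mu_m(b)=\sum_i\alpha_i\,\mu_m(b_i)$.
\item[(b)] If $b$ is stationary conditionally on a random parameter $W$, then $\mu_m$ of the conditional law is a measurable function of $W$, with expectation $\mu_m(b)$.
\end{description}
\end{lemma}

\begin{proof}
Since $\Pi\xi=0$, the minimizer in~\eqref{eq:kstar} solves $G=\kappa\Pi b(\xi+G)$. The operator $B=\Pi b\Pi$ is self-adjoint with norm at most $1$, and
\begin{equation}\label{eq:resolvent}
\xi\cdot k^\star\xi=\langle\xi,k\xi\rangle-k_0\kappa^2\big\langle\Pi b\xi,(I-\kappa B)^{-1}\Pi b\xi\big\rangle.
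\end{equation}
Let $\gamma=(\sqrt\Lambda-1)/(\sqrt\Lambda+1)\leq e^{-2/\sqrt\Lambda}$. The generating function of the Chebyshev polynomials $T_j$ gives
\[
\frac1{1-\kappa x}=\frac{\Lambda+1}{2\sqrt\Lambda}\Big(1+2\sum_{j\geq1}\gamma^jT_j(x)\Big),\qquad|x|\leq1.
\]
We set $\mu_1(b)=\EE\fint_{Q_\ell}b$ and $\xi\cdot\mu_m(b)\xi=\langle\Pi b\xi,T_{m-2}(B)\Pi b\xi\rangle$ for $m\geq2$, so that $|\mu_m(b)|\leq1$. Then~\eqref{eq:expansion} holds with
\[
c_1=-\frac{\Lambda-1}2,\qquad c_2=-\frac{(\Lambda-1)^2}{4\sqrt\Lambda},\qquad c_m=2\gamma^{m-2}c_2\quad(m\geq3).
\]
Since $\Lambda-1=\gamma(\sqrt\Lambda+1)^2\leq4\Lambda\gamma$, we have $|c_m|\leq8\Lambda^{3/2}\gamma^m$. With $\gamma/(1-\gamma)\leq\sqrt\Lambda/2$, this yields~\eqref{eq:tail}.

The number $\xi\cdot\mu_m(b)\xi$ is a fixed linear combination of the quantities
\[
a_p(b,\xi)=\langle\xi,b\,\Pi\,b\cdots\Pi\,b\,\xi\rangle\qquad(\text{$p$ factors $b$}),\qquad1\leq p\leq m.
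\]
Translations by $\RR^d$ act on stationary fields as a strongly continuous unitary group. In its spectral representation, $\Pi$ is the multiplier $\zeta\otimes\zeta/|\zeta|^2$, extended by $0$ at $\zeta=0$. Let $g_s$ be the heat kernel, and let $\Gamma_\eta=-\int_\eta^{1/\eta}\nabla^2g_s\,ds\in L^1(\RR^d)$ for $0<\eta<1$. Convolution with $\Gamma_\eta$ is the multiplier $(e^{-\eta|\zeta|^2}-e^{-|\zeta|^2/\eta})\,\zeta\otimes\zeta/|\zeta|^2$. It is therefore a contraction that converges strongly to $\Pi$ as $\eta\to0$. Consequently,
\begin{multline}\label{eq:ap}
a_p(b,\xi)=\lim_{\eta\to0}\fint_{Q_\ell}dx_1\int_{(\RR^d)^{p-1}}dx_2\dots dx_p\\
\xi\cdot\EE\big[b(x_1)\Gamma_\eta(x_1-x_2)b(x_2)\cdots\Gamma_\eta(x_{p-1}-x_p)b(x_p)\big]\xi.
\end{multline}
For fixed $\eta$, the integral converges absolutely, is linear in $\cK_p[b]$ and is bounded by $|\xi|^2$. This proves (a), and (b) follows by dominated convergence.
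\end{proof}

\begin{lemma}\label{lem:weights}
The weights~\eqref{eq:weights} satisfy $\sum_tw_t\,q(t)=q(0)$ for every polynomial $q$ of degree at most $D$, and
\[
\sum_{t=1}^\ell|w_t|\leq(D+1)\exp(2D^2/\ell).
\]
\end{lemma}

\begin{proof}
The first assertion follows by expanding $q$ on the $\phi_n$. By the Cauchy--Schwarz inequality, $(\sum_t|w_t|)^2\leq\ell\sum_tw_t^2=\sum_{n\leq D}\phi_n(0)^2$.

Up to normalization, $\phi_n(x+1)$ is the discrete Chebyshev polynomial $p_n(x)=n!\,\Delta^n\big[\binom xn\binom{x-\ell}n\big]$, where $\Delta$ is the forward difference. It satisfies~\cite[Section~2.8]{szego}
\[
\frac1\ell\sum_{x=0}^{\ell-1}p_n(x)^2=\frac1{2n+1}\prod_{i=1}^n(\ell^2-i^2).
\]
Since $\binom xn$ vanishes at $x=0,\dots,n-1$, only one term of the difference remains at $x=-1$, and $|p_n(-1)|=\prod_{i=1}^n(\ell+i)$. For $n\leq D\leq\ell/2$, we obtain
\[
\phi_n(0)^2=(2n+1)\prod_{i=1}^n\frac{\ell+i}{\ell-i}\leq(2n+1)\exp\Big(\sum_{i=1}^D\frac{4i}\ell\Big)\leq(2n+1)\,e^{4D^2/\ell}.
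\]
It remains to sum over $n$.
\end{proof}

\subsection{Extrapolation in the number of cuts}\label{sec:extrap}

\begin{theorem}\label{th:extrap}
Let $J\geq1$ and $\ell\geq2\nu J$, and let $w_t$ be the weights of degree $\nu J$. For every law in $\cP_\Lambda$,
\[
\Big|k^\star-\sum_{t=1}^\ell w_t\,k_t^\star\Big|\leq8\Lambda^2(\nu J+1)\exp\Big(\frac{2\nu^2J^2}\ell-\frac{2J}{\sqrt\Lambda}\Big).
\]
\end{theorem}

\begin{proof}
For a finite set $S$ of sites, let $\pi_S(t)$ be the probability that no site of $S$ is erased. Let $s_{y,i}$ be the number of distinct values of $z_i$ among the sites $z\in S$ tested by $(y,i)$. Then $\sum_{y,i}s_{y,i}\leq\nu|S|$, and
\begin{equation}\label{eq:pi}
\pi_S(t)=\prod_{y,i}\binom{\ell-s_{y,i}}t\binom\ell t^{-1}=\prod_{y,i}\ \prod_{j=0}^{s_{y,i}-1}\frac{\ell-t-j}{\ell-j}.
\end{equation}
This is a polynomial in $t$ of degree at most $\nu|S|$, with $\pi_S(0)=1$.

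Condition on the cuts. Distinct pieces are not adjacent, so the restrictions of $b$ to them are independent. By stationarity, each restriction has the law prescribed in~\eqref{eq:patchwork}. Thus $b_t$ has the law of $b$ set to zero on the erased cells, the cuts being independent of $b$. If $S$ is the set of sites whose cells contain $x_1,\dots,x_p$, it follows that
\[
\cK_p[b_t](x_1,\dots,x_p)=\pi_S(t)\,\cK_p[b](x_1,\dots,x_p).
\]
Lemma~\ref{lem:weights} gives $\sum_tw_t\,\cK_p[b_t]=\cK_p[b]$ for $p\leq J$. By Lemma~\ref{lem:expansion}(a), $\sum_tw_t\,\mu_m(b_t)=\mu_m(b)$ for $m\leq J$. Since $\sum_tw_t=1$, the error is at most $(1+\sum_t|w_t|)\sum_{m>J}|c_m|$. We conclude with~\eqref{eq:tail} and Lemma~\ref{lem:weights}.
\end{proof}

\begin{remark}\label{rem:cost}
Take $J=\lceil C_\Lambda\log(1/\delta)\rceil$ and $\ell=(\nu J)^2$. The error above is then at most $\delta$, and $\sum_t|w_t|\leq CJ$. It is thus enough to compute each $k_t^\star$ with accuracy $\delta/J$, by any method suited to media of finite range. For unit range, the method of~\cite[Theorem~1.1]{HMS} attains an accuracy $\delta'$ by solving $O(\log(1/\delta'))$ elliptic problems on domains of volume $O(\delta'^{-2})$. With this choice, $k^\star$ is obtained with accuracy $O(\delta)$ from samples of side $O(\log^2(1/\delta))$, and the total volume of the computational domains is $\delta^{-2}$ times a power of $\log(1/\delta)$.
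\end{remark}

\subsection{An exact local representation}\label{sec:rep}

The patchwork~\eqref{eq:patchwork} consumes infinitely many windows. Reusing finitely many creates spurious correlations, which we remove by a second extrapolation.

\begin{theorem}\label{th:representation}
Let $\ell_m=\lceil5\nu^2\sqrt\Lambda\rceil\,m$. For each $m\geq1$, there is a measurable matrix-valued function $G_m$ of $\ell_m^2$ fields on $Q_{3\ell_m}$, which depends only on $d$, $\Lambda$ and $m$, such that
\begin{equation}\label{eq:boundG}
|G_m|\leq C\Lambda^{3/2}m^2e^{-m/\sqrt\Lambda}
\end{equation}
everywhere, and such that, for every law in $\cP_\Lambda$ and independent windows $W_i$ of side $3\ell_m$,
\begin{equation}\label{eq:meanG}
\EE\,G_m(W_1,\dots,W_{\ell_m^2})=c_m\,\mu_m(b).
\end{equation}
In particular, $k^\star=k_0I+\sum_{m\geq1}\EE\,G_m$.
\end{theorem}

\begin{proof}
We work with an arbitrary integer $\ell\geq2\nu m$ and specialize to $\ell=\ell_m$ at the end. Let $n=\ell^2$, and let $w_t$ be the weights of degree $D=\nu m$. The argument has three steps.

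\medskip
\noindent{\bf Step 1: definition of $G_m$.}
For $\beta\geq0$ and $u\in\{1,\dots,n\}^r$, let $r_v$ be the number of entries of $u$ equal to $v$, and set
\[
q_\beta(u)=\frac{\prod_{v=1}^n\prod_{i=0}^{r_v-1}(1+i\beta)}{\prod_{i=0}^{r-1}(n+i\beta)}.
\]
This is the law of $r$ draws from a P\'olya urn that initially holds one ball of each of $n$ colours, and to which $\beta$ balls of the drawn colour are added after each draw. These laws are symmetric and consistent. They therefore define an exchangeable, hence stationary, family of labels $(\iota_z)_{z\in\ZZ^d}$, which we take independent of the cuts.

Fix symmetric fields $W=(W_1,\dots,W_n)$ on $Q_{3\ell}$, with $|W_i|\leq1$. Let $b^W_{t,\beta}$ be defined by~\eqref{eq:patchwork}, with $W_{z(P)}$ replaced by $W_{\iota_{z(P)}}$. For fixed $W$, this is an $\ell\ZZ^d$-stationary field, whose randomness comes from the cuts and the labels. We set
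\begin{equation}\label{eq:defG}
G_m(W)=c_m\sum_{t,s=1}^\ell w_t\,w_s\,H(s-1)\,\mu_m\big(b^W_{t,s-1}\big),\qquad H(\beta)=\prod_{i=0}^{m-1}\frac{n+i\beta}{n-i}.
\end{equation}

\medskip
\noindent{\bf Step 2: expectation.}
For $r\leq m$, the function $\beta\mapsto H(\beta)q_\beta(u)$ is a polynomial of degree at most $m$. At $\beta=-1$, the urn samples without replacement and $H(-1)=1$. By Lemma~\ref{lem:weights},
\begin{equation}\label{eq:urn}
\sum_{s=1}^\ell w_s\,H(s-1)\,q_{s-1}(u)=\frac{\one_{\{\text{the entries of $u$ are distinct}\}}}{n(n-1)\cdots(n-r+1)}.
\end{equation}

Now let the $W_i$ be independent windows, and denote by $b_{t,\beta}$ the field $b^W_{t,\beta}$ with $W$ random. Fix $x_1,\dots,x_p$ with $p\leq m$, let $S$ be the corresponding set of sites, and condition on the cuts. If a site of $S$ is erased, then $b_{t,\beta}(x_1)\otimes\dots\otimes b_{t,\beta}(x_p)=0$. Otherwise $S$ meets $r\leq m$ pieces, and the conditional expectation of this product is $\sum_uq_\beta(u)\Phi(u)$. Here $\Phi(u)$ is its expectation given the cuts and given that the pieces carry the labels $u$. It does not depend on $\beta$. When the entries of $u$ are distinct, the pieces are filled with independent windows, so that $\Phi(u)=\cK_p[b](x_1,\dots,x_p)$, as in the proof of Theorem~\ref{th:extrap}.

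We apply~\eqref{eq:urn} and then average over the cuts. This gives
\[
\sum_{s=1}^\ell w_s\,H(s-1)\,\cK_p[b_{t,s-1}](x_1,\dots,x_p)=\pi_S(t)\,\cK_p[b](x_1,\dots,x_p).
\]
By~\eqref{eq:pi} and Lemma~\ref{lem:weights}, summing against $w_t$ turns the right-hand side into $\cK_p[b](x_1,\dots,x_p)$. Parts (a) and (b) of Lemma~\ref{lem:expansion} now yield~\eqref{eq:meanG}.

\medskip
\noindent{\bf Step 3: bound.}
Since $n\geq2m$, we have for $1\leq s\leq\ell$
\[
0<H(s-1)=\prod_{i=0}^{m-1}\Big(1+\frac{is}{n-i}\Big)\leq e^{m^2\ell/n}=e^{m^2/\ell}.
\]
Together with $|\mu_m|\leq1$ and Lemma~\ref{lem:weights}, this shows that
\[
|G_m|\leq|c_m|\,(\nu m+1)^2\exp(5\nu^2m^2/\ell).
\]
For $\ell=\ell_m$, the exponential is at most $e^{m/\sqrt\Lambda}$, and~\eqref{eq:boundG} follows from~\eqref{eq:tail}.
\end{proof}

Randomizing the index of the series, as in~\cite{RG}, removes the bias altogether.

\begin{coro}
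Draw an integer $m\geq1$ with probability $p_m$ proportional to $m^2e^{-m/\sqrt\Lambda}$, and evaluate $G_m$ on independent windows. Then $k_0I+G_m/p_m$ is bounded by $C\Lambda^3$, and its expectation is exactly $k^\star$ for every law in $\cP_\Lambda$. The side $3\ell_m$ of the windows has an exponential tail.
\end{coro}

\begin{proof}
Use Theorem~\ref{th:representation} and $\sum_mm^2e^{-m/\sqrt\Lambda}\leq C\Lambda^{3/2}$.
\end{proof}

\subsection{Bias and fluctuations for a given set of samples}\label{sec:error}

\begin{theorem}\label{th:error}
For all $L,M\geq1$, there is an estimator $\widehat k$ such that, for every law in $\cP_\Lambda$ and every $s>0$,
\begin{gather}
|\EE\widehat k-k^\star|\leq C\Lambda^2\exp\Big(-\frac c\Lambda\min\big(L,N^{1/(d+2)}\big)\Big),\label{eq:bias}\\
\PP\Big(|\widehat k-\EE\widehat k|\geq s\,\Lambda^{4+d/2}N^{-1/2}\Big)\leq Ce^{-cs^2}.\label{eq:fluct}
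\end{gather}
Moreover,
\begin{gather}
\cR(L,M)\leq C\Lambda^{4+d/2}N^{-1/2}+C\Lambda^2e^{-cL/\Lambda},\label{eq:risk}\\
\inf_M\cR(L,M)\leq C\Lambda^2e^{-cL/\sqrt\Lambda}.\label{eq:riskinf}
\end{gather}
\end{theorem}

At fixed $\Lambda$, the bias is thus $O(e^{-c_\Lambda L})$ as soon as $M\geq L^2$. For a single sample, it is $O(\exp(-c_\Lambda L^{d/(d+2)}))$.

\begin{proof}
Let $R=\min(L,N^{1/(d+2)})$ and $J=\lfloor R/(8\ell_1)\rfloor$, so that $8\ell_m\leq R$ for $m\leq J$. For such $m$, the cubes $4\ell_my+Q_{3\ell_m}$ with $y\in\{0,\dots,\lfloor L/(4\ell_m)\rfloor-1\}^d$ lie in $Q_L$ and are pairwise non-adjacent. The data therefore contain at least $N/(8\ell_m)^d$ independent windows of side $3\ell_m$. We group them into $n_m\geq N/(8\ell_m)^{d+2}\geq1$ disjoint batches of $\ell_m^2$ windows. Let $\overline G_m$ be the average of $G_m$ over these batches, and set
\[
\widehat k=k_0I+\sum_{m=1}^J\overline G_m.
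\]
By~\eqref{eq:meanG} and~\eqref{eq:tail}, the bias is at most $4\Lambda^2e^{-2J/\sqrt\Lambda}$. Since $\ell_1\leq C\sqrt\Lambda$, this gives~\eqref{eq:bias}.

Let $X_m$ be a fixed entry of $\overline G_m-\EE\overline G_m$. By Hoeffding's lemma and~\eqref{eq:boundG}, $\EE e^{\lambda X_m}\leq e^{\lambda^2v_m^2/2}$ for all real $\lambda$, where
\[
v_m=C\Lambda^{3/2}m^2e^{-m/\sqrt\Lambda}\,(\sqrt\Lambda\,m)^{(d+2)/2}N^{-1/2}.
\]
The $X_m$ are not independent, but H\"older's inequality with the exponents $v/v_m$, where $v=\sum_{m\leq J}v_m$, shows that $\EE\exp(\lambda\sum_mX_m)\leq e^{\lambda^2v^2/2}$. Since $v\leq C\Lambda^{4+d/2}N^{-1/2}$, we obtain~\eqref{eq:fluct}. Estimate~\eqref{eq:risk} follows, because $\exp(-cN^{1/(d+2)}/\Lambda)\leq C\Lambda^{1+d/2}N^{-1/2}$.

For~\eqref{eq:riskinf}, we use~\eqref{eq:defG} with $\ell=2\nu m$. The resulting functions are still bounded and satisfy~\eqref{eq:meanG}, and their windows fit in $Q_L$ for $m\leq J=\lfloor L/(6\nu)\rfloor$. As $M\to\infty$, the variances of their averages tend to zero uniformly over $\cP_\Lambda$. Only the bias $4\Lambda^2e^{-2J/\sqrt\Lambda}$ remains.
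\end{proof}

The finite range assumption can be relaxed. The next statement covers, for instance, Poisson--Voronoi polycrystals with independent grains. There, $k^r$ is obtained by setting the coefficient to $I$ wherever the nearest Poisson point is at distance more than $r/2$.

\begin{coro}
Let $k$ be $\ZZ^d$-stationary, with $I\leq k\leq\Lambda I$. Assume that, for each integer $r\geq1$, there is a field $k^r$, jointly stationary with $k$, such that the law of $k^r(r\,\cdot)$ is in $\cP_\Lambda$ and $\PP(k\not\equiv k^r\text{ on }Q_1)\leq C_0e^{-r/C_0}$. For $\delta\leq1/2$, a root mean square error $\delta$ on $k^\star$ is then attained with $L\leq K\log^2(1/\delta)$ and $N\leq K\delta^{-2}\log^d(1/\delta)$, where $K$ depends only on $d$, $\Lambda$ and $C_0$.
\end{coro}

\begin{proof}
The convolutions with $\Gamma_\eta$ are uniformly bounded on $L^4(\RR^d)$ by Mikhlin's theorem, hence on stationary $L^4$ fields by transference~\cite{CW}. By interpolation, $\kappa\|\Pi\|_{L^p\to L^p}<1$ for some $p>2$. The minimizers $G$ and $G^r$ in~\eqref{eq:kstar} are therefore bounded in $L^p$, uniformly in $r$. The identity
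\[
\xi\cdot\big(k^\star-(k^r)^\star\big)\xi=\langle\xi+G^r,(k-k^r)(\xi+G)\rangle
\]
and H\"older's inequality give $|k^\star-(k^r)^\star|\leq C_\Lambda(C_0e^{-r/C_0})^{1-2/p}$.

Take the estimator of Theorem~\ref{th:error} for $k^r(r\,\cdot)$, with side of order $\log(1/\delta)$ and volume of order $\delta^{-2}$. Project it onto the matrices between $I$ and $\Lambda I$, and apply it to the samples of $k(r\,\cdot)$. These coincide with the samples of $k^r(r\,\cdot)$ except with probability $NC_0e^{-r/C_0}$. It suffices to take for $r$ a large multiple of $\log(1/\delta)$.
\end{proof}

\section{Optimality}\label{sec:optimal}

\begin{theorem}\label{th:optimal}
For every $\Lambda>1$ and all $L,M\geq1$,
\begin{equation}\label{eq:lower1}
\cR(L,M)\geq c_\Lambda\big(N^{-1/2}+e^{-C_\Lambda L}\big).
\end{equation}
If $d\geq3$ and $\Lambda\geq2$, then also
\begin{equation}\label{eq:lower2}
\cR(L,M)\geq c\,\Lambda^{-C}e^{-CL/\sqrt\Lambda}.
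\end{equation}
The exponential terms are also lower bounds for the largest bias, over $\cP_\Lambda$, of any estimator.
\end{theorem}

By~\eqref{eq:riskinf} and~\eqref{eq:lower2}, when $d\geq3$, $\Lambda\geq2$ and $\delta\leq c\Lambda^{-C}$ for suitable $c$ and $C$, the smallest side $L$ that allows for an accuracy $\delta$ is comparable to $\sqrt\Lambda\log(1/\delta)$.

To obtain the exponential terms, we exhibit two laws in $\cP_\Lambda$ that coincide on $Q_L$. Every estimator has the same distribution under both. Its bias, and thus its error, is then at least half the distance between the two homogenized matrices, for one of the two laws.

\subsection{Two laws that coincide on a cube}

A \emph{run} is a set of $L+1$ consecutive integers. We set $\tau=1/(e(L+2))$.

\begin{lemma}\label{lem:signs}
There is a stationary sequence $(\sigma_i)_{i\in\ZZ}$ of random signs such that, for every finite $A\subset\ZZ$, the moment $\EE\prod_{i\in A}\sigma_i$ equals $\tau^r$ if $A$ is the union of $r\geq0$ pairwise non-adjacent runs, and $0$ otherwise.
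\end{lemma}

\begin{proof}
Let $\mathfrak m(A)$ be the prescribed moment and $Z_n=\sum_{A\subset\{1,\dots,n\}}\mathfrak m(A)\prod_{i\in A}\sigma_i$. Then $Z_n=1$ for $n\leq L$, including $n\leq0$, and
\[
Z_n=Z_{n-1}+\tau\,\sigma_{n-L}\cdots\sigma_n\,Z_{n-L-2}\qquad(n\geq L+1).
\]
Let $q=1-1/(L+2)$. We claim that $Z_n\geq qZ_{n-1}>0$. If this holds for all smaller indices, then $Z_{n-L-2}\leq q^{-L-1}Z_{n-1}\leq eZ_{n-1}$, and so $Z_n\geq(1-e\tau)Z_{n-1}=qZ_{n-1}$. Thus $Z_n$ is a probability density with respect to uniform signs, and it has the required moments. These densities and their translates are consistent, and Kolmogorov's theorem applies.
\end{proof}

We define two laws for signs $(\sigma_z)_{z\in\ZZ^d}$. Under $\PP_0$, the signs are independent and uniform. Under $\PP_1$, the lines of sites parallel to $e_1$ carry independent copies of the sequence of Lemma~\ref{lem:signs}. In both cases, the moments factorize over non-adjacent sets of sites, so that such sets are independent. Since no run fits in $Q_L$, the two laws coincide there. Any coefficient between $I$ and $\Lambda I$ whose restriction to each cell is a fixed function of the sign of this cell therefore gives two laws in $\cP_\Lambda$ that coincide on $Q_L$.

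We shall compare the two homogenized matrices through one Taylor coefficient in an auxiliary parameter. Let $f(\lambda)=\sum_nf_n\lambda^n$ be holomorphic and bounded by $K$ for $|\lambda|<\lambda_0$, and let $\mathcal I\subset(0,\lambda_0/2]$ be a closed segment of positive length. The two-constants theorem~\cite[Section~4.3]{ransford}, applied in the disc slit along $\mathcal I$, gives $|f|\leq K(\max_{\mathcal I}|f|/K)^\theta$ for $|\lambda|\leq\lambda_0/2$. Here $\theta\in(0,1]$ depends only on $\mathcal I/\lambda_0$. By Cauchy's formula,
\begin{equation}\label{eq:twoconst}
\max_{\mathcal I}|f|\geq K\big((\lambda_0/2)^n\,|f_n|/K\big)^{1/\theta}\qquad\text{for all $n\geq0$}.
\end{equation}

\subsection{Lower bound for a fixed contrast}

We prove~\eqref{eq:lower1}, one term at a time.

\paragraph{The exponential term.}
Let $U$ be the ball of radius $1/8$ at the centre of $Q_1$, and let
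\[
b(x)=\sum_{z\in\ZZ^d}\sigma_z\,\one_U(x-z)\ e_1\otimes e_1.
\]
As in~\eqref{eq:resolvent}, $e_1\cdot(I-\lambda b)^\star e_1=1-\sum_{p\geq1}a_p(b,e_1)\lambda^p$ for real $|\lambda|<1$, with $|a_p|\leq1$. The difference $f(\lambda)$ between the values of this series under $\PP_0$ and $\PP_1$ is holomorphic and bounded by $2$ for $|\lambda|<1/2$.

We compute its coefficient of order $n=L+1$ from~\eqref{eq:ap}. The expectations of $\sigma_{z_1}\cdots\sigma_{z_n}$ under the two laws differ only if $z_1,\dots,z_n$ enumerate a run parallel to $e_1$, and they then differ by $\tau$. Away from the origin, the entry $(1,1)$ of $\Gamma_\eta$ converges locally uniformly to
\[
\Gamma(x)=\frac{|x|^2-d\,x_1^2}{|\mathbb S^{d-1}|\,|x|^{d+2}}.
\]
Hence
\[
f_n=\tau\sum_{(z_1,\dots,z_n)}\ \int_{U^n}\prod_{j=1}^{n-1}\Gamma(z_j+x^j-z_{j+1}-x^{j+1})\,dx^1\dots dx^n,
\]
where the sum is over the enumerations of runs with $z_1=0$. Each argument of $\Gamma$ has a first component of modulus at least $3/4$ and a transverse part of norm at most $1/4$. All the factors are thus negative, and all the terms of the sum have the same sign. Keeping only the term $z_j=(j-1)e_1$, we get $|f_n|\geq\tau c^n$.

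By~\eqref{eq:twoconst}, there is some $0<\lambda\leq\min(\kappa,1/4)$ with $|f(\lambda)|\geq c_\Lambda e^{-C_\Lambda L}$. The coefficient $k_0(I-\lambda b)$ lies between $I$ and $\Lambda I$, and provides the required pair of laws.

\paragraph{The statistical term.}
This is the classical two-point argument (compare~\cite[Proposition~1.1]{mourrat}). Let $k$ be scalar and constant on each cell, with independent values of density $\varphi^2$, where $\varphi\in C_c^\infty((1,\Lambda))$. For small $h>0$, the law of $(1+h)k$ is also in $\cP_\Lambda$, and its homogenized matrix $(1+h)k^\star$ is at distance at least $h$ from $k^\star$. The squared Hellinger distance between the two laws is at most $C_\Lambda h^2$ for one cell, hence at most $C_\Lambda Nh^2$ for the data. For $h=c_\Lambda N^{-1/2}$, the total variation distance is at most $1/2$. Under one of the two laws, any estimator then has an error of at least $h/2$ with probability at least $1/4$. This proves~\eqref{eq:lower1}.

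\appendix

\section{Dependence on the contrast}\label{sec:contrast}

We prove here~\eqref{eq:lower2}, for $d\geq3$. Since $\cP_2\subset\cP_\Lambda$, the bound for $2\leq\Lambda\leq C$ follows from the previous section, and we may assume that $\Lambda$ is large. The medium consists of strongly anisotropic cables, along which a signal travels over a distance of order $\sqrt\Lambda$. Each cell with $\sigma=-1$ twists the cable by half a turn, which reverses the signal. The effective conductivity is then sensitive to the product of the signs along a run.

\subsection{Twisted cables}

Each line of cells parallel to $e_1$ contains a cylinder $\RR\times\mathsf D$ around its axis, where $\mathsf D$ is the ball of radius $1/4$ in $\RR^{d-1}$. Let $\cZ$ be the union of these cylinders and $\cO$ its complement. We describe one cylinder, with signs $(\sigma_i)_{i\in\ZZ}$, in coordinates $(s,y)$ centred on its axis.

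Fix a smooth function $\chi\geq0$, $\chi\not\equiv0$, supported in $(0,1/2)$, with $|\chi'|\leq1$. Fix also a smooth function $\vartheta_0$, equal to $0$ on $[0,1/2]$ and to $\pi$ on $[3/4,1]$. Define $\vartheta$ by $\vartheta(0)=0$ and
\[
\vartheta(s)=\vartheta(i)+\tfrac12(1-\sigma_i)\,\vartheta_0(s-i)\qquad\text{for }i\leq s\leq i+1.
\]
The signs $\epsilon_i=\cos\vartheta(i)$ satisfy $\epsilon_{i+1}=\sigma_i\epsilon_i$. Denoting by $R_\vartheta$ the rotation of angle $\vartheta$ in the plane $(y_1,y_2)$, we set
\[
h(s)=\sum_{i\in\ZZ}\epsilon_i\,\chi(s-i),\qquad\Psi(s,y)=\big(s+h(s)\,y_1,\ R_{\vartheta(s)}y\big).
\]
The map $\Psi$ is a diffeomorphism of each set $[i,i+1]\times\mathsf D$, and the derivatives of $\Psi$ and $\Psi^{-1}$ are bounded by $C$. For $0<\rho\leq1$, let $A_0={\rm diag}(1,\rho^2,\dots,\rho^2)$, and define $A$ in the cylinder by
\[
A\circ\Psi=\frac{D\Psi\,A_0\,D\Psi^T}{\det D\Psi}.
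\]
Then $c\rho^2I\leq A\leq CI$, and $\int A\nabla u\cdot\nabla u=\int A_0\nabla(u\circ\Psi)\cdot\nabla(u\circ\Psi)$ on each set $[i,i+1]\times\mathsf D$. On this set, $\Psi$ is the rotation $R_{\vartheta(i)}$ followed by a map that depends only on $\sigma_i$. Since $A_0$ is invariant under this rotation, the restriction of $A$ to the cell $i$ is a fixed function of $\sigma_i$.

\subsection{Energy of the cables}

Let $\cV_0\subset\cV$ be the set of gradients of stationary functions that vanish in $\cO$. It is closed, by the Poincar\'e inequality in $\mathsf D$. We consider
\begin{equation}\label{eq:cable}
\cE=\min_{G\in\cV_0}\ \langle e_1+G,\one_\cZ A(e_1+G)\rangle\leq C,
\end{equation}
and denote by $\cE_0$ and $\cE_1$ its values under $\PP_0$ and $\PP_1$.

\begin{lemma}\label{lem:cable}
We have $|\cE_1-\cE_0|\geq c\rho^4e^{-C\rho L}$.
\end{lemma}

\begin{proof}
Let $(\psi_j)$ be an orthonormal basis of Dirichlet eigenfunctions in $\mathsf D$, with $-\Delta\psi_j=\omega_j^2\psi_j$ and $\omega_j>0$, and let $\alpha_j=\int_{\mathsf D}y_1\psi_j$. For $\varphi\in C_c^\infty(\RR)$, the $A_0$-harmonic function of finite energy with boundary values $\varphi(s)y_1$ has the form $\varphi(s)y_1+\sum_jU_j(s)\psi_j(y)$. The $U_j$ minimize its energy
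\[
\rho^2|\mathsf D|\int_\RR\varphi^2+\sum_j\int_\RR\Big((\alpha_j\varphi'+U_j')^2+\rho^2\omega_j^2U_j^2\Big).
\]
Minimizing in Fourier variables, we find that this energy equals
\begin{equation}\label{eq:quadratic}
\rho^2|\mathsf D|\int_\RR\varphi^2+\sum_j\frac{\alpha_j^2\,\rho\omega_j}2\iint\varphi'(s)\varphi'(s')\,e^{-\rho\omega_j|s-s'|}\,ds\,ds'.
\end{equation}
Let $V$ be the function obtained for $\varphi=\chi$. It decays exponentially in $s$, and it is odd in $y_1$ and even in $y_2$. Set $g(n)=\int_{\RR\times\mathsf D}A_0\nabla V\cdot\nabla V(\cdot-ne_1)$. We polarize~\eqref{eq:quadratic} and integrate by parts in $s$ and $s'$. For $n\geq1$, the supports of $\chi$ and $\chi(\cdot-n)$ are disjoint, and we obtain
\[
g(n)=-\sum_j\frac{\alpha_j^2(\rho\omega_j)^3}2\,e^{-\rho\omega_jn}\int\chi(s)e^{\rho\omega_js}\,ds\int\chi(s)e^{-\rho\omega_js}\,ds.
\]
All the terms have the same sign, and the product of the two integrals is at least $(\int\chi)^2$. Keeping one fixed $j$ with $\alpha_j\neq0$, we get $|g(L+1)|\geq c\rho^3e^{-C\rho L}$.

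The function $v(s,y)=s+\sum_i\epsilon_iV(s-i,y)$ is $A_0$-harmonic and equals $s+h(s)y_1$ on the boundary. Hence $u=v\circ\Psi^{-1}$ is $A$-harmonic and equals $x_1$ on the boundary. Adding $\pi$ to $\vartheta$ composes both $v$ and $\Psi$ with $R_\pi$, and so leaves $u$ unchanged. The function $u-x_1$, extended by zero to $\cO$, is therefore stationary. Its gradient satisfies the Euler--Lagrange equation of~\eqref{eq:cable}, and is thus the minimizer.

We compute its energy from $v$. The cross term between $s$ and $V$ vanishes because $V$ is odd in $y_1$. The expectation of $\epsilon_i\epsilon_{i+n}=\sigma_i\cdots\sigma_{i+n-1}$ does not depend on $i$. Hence
\[
\cE=|\mathsf D|+g(0)+2\sum_{n\geq1}g(n)\,\EE[\sigma_0\cdots\sigma_{n-1}].
\]
By Lemma~\ref{lem:signs}, $\cE_1-\cE_0=2\tau g(L+1)$. We conclude with $\tau\geq c\rho\,e^{-\rho L}$.
\end{proof}

\subsection{From the cables to the homogenized coefficient}

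For $\lambda>0$, let $k^\lambda=\one_\cO I+\lambda\one_\cZ A$ and $F(\lambda)=e_1\cdot(k^\lambda)^\star e_1$.

\begin{lemma}\label{lem:analytic}
There is $\lambda_0>0$, depending only on $d$, such that $F$ extends to a holomorphic function on $|\lambda|<\lambda_0$, with $|F|\leq C$ and $F'(0)=\cE$.
\end{lemma}

\begin{proof}
Let $X_0$ be a linear extension operator from the annulus $\{1/4<|y|<1/2\}$ to $\mathsf D$, bounded in both $L^2$ and $H^1$. For a stationary function $w$, let $\overline w(s)$ be the mean of $w(s,\cdot)$ on the annulus around a given cylinder. Define $Xw=w$ in $\cO$, and $Xw=\overline w(s)+X_0(w(s,\cdot)-\overline w(s))$ in this cylinder. The annulus is connected because $d\geq3$, so the Poincar\'e--Wirtinger inequality gives $\|\nabla Xw\|\leq C\|\one_\cO\nabla w\|$. In addition, $\nabla(w-Xw)\in\cV_0$.

Let $\cV_1$ be the orthogonal complement of $\cV_0$ in $\cV$ for the scalar product $\langle G,k^1G'\rangle$. The component $G$ of $\nabla w$ in $\cV_1$ equals $\nabla w$ in $\cO$, and its energy is at most that of $\nabla Xw$. By density, we deduce that
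\[
\langle G,\one_\cZ AG\rangle\leq C_1\|\one_\cO G\|^2\qquad\text{for all }G\in\cV_1,
\]
with $C_1$ depending only on $d$. Thus $\cV_1$ is a Hilbert space for $(G,G')=\langle G,\one_\cO G'\rangle$, and the left-hand side is the quadratic form of an operator $T$ with $0\leq T\leq C_1$.

Let $E\in e_1+\cV_0$ be the optimal field in~\eqref{eq:cable}. The linear form $G\mapsto\langle E,\one_\cZ AG\rangle$ is represented by some $Y\in\cV_1$ with $(Y,Y)\leq C_1\cE$. Since $\cO$ is invariant in the direction $e_1$, we have $\langle e_1,\one_\cO G\rangle=0$ for all $G\in\cV$. Minimizing in~\eqref{eq:kstar} first over $\cV_0$ and then over $\cV_1$, we find
\begin{align*}
F(\lambda)&=|\cO\cap Q_1|+\min_{G\in\cV_1}\Big\{(G,G)+\lambda\big(\cE+2(Y,G)+(G,TG)\big)\Big\}\\
&=|\cO\cap Q_1|+\lambda\cE-\lambda^2\big(Y,(I+\lambda T)^{-1}Y\big).
\end{align*}
The claim follows with $\lambda_0=1/(2C_1)$.
\end{proof}

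Let $f$ be the difference between the functions $F$ under $\PP_1$ and $\PP_0$. We apply~\eqref{eq:twoconst} with $n=1$ and $\mathcal I=[\lambda_0/4,\lambda_0/2]$. By Lemmas~\ref{lem:cable} and~\ref{lem:analytic}, there is $\lambda\in\mathcal I$ such that
\[
|f(\lambda)|\geq c\,\rho^Ce^{-C\rho L}.
\]
For all $\lambda\in\mathcal I$, we have $c_*\rho^2I\leq k^\lambda\leq C_*I$, where $c_*\leq1\leq C_*$ depend only on $d$. We choose $\rho^2=C_*/(c_*\Lambda)$, which is at most $1$ when $\Lambda$ is large. The coefficient $k^\lambda/(c_*\rho^2)$ then defines two laws in $\cP_\Lambda$ that coincide on $Q_L$, and whose homogenized matrices are at distance at least $|f(\lambda)|$. This proves~\eqref{eq:lower2} and completes the proof of Theorem~\ref{th:optimal}.

\end{document}
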